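\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title{The Calabrese--Cardy Formula for the R\'enyi Entropies\\ of the Heisenberg Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Conformal field theory predicts that the entanglement in the ground state of a critical spin chain grows logarithmically, at a rate fixed by the central charge. We prove this prediction for the spin-$\frac12$ Heisenberg antiferromagnet and every integer R\'enyi index $n\ge2$. In an open chain of length $L$, the entropy of the first $\ell$ spins is $\frac1{12}(1+\frac1n)\log\big(\frac{2L}{\pi}\sin\frac{\pi\ell}{L}\big)$, up to a slowly varying function of $L$ for each parity of $\ell$. A block of $\ell$ spins in the bulk has entropy $\frac16(1+\frac1n)\log\ell+o(\log\ell)$.

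The entropies are expressed through partition functions of a loop model on branched surfaces. We show that the height function on such a surface converges to the Gaussian free field, and that this field determines the ratios of partition functions. The proof starts from the recent planar scaling limit theorems of Averous, Duminil-Copin, He, Lammers and Manolescu.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
Consider a critical quantum spin chain whose low-energy behavior is governed by a conformal field theory of central charge $c$. Following Holzhey, Larsen and Wilczek \cite{HLW} and Vidal, Latorre, Rico and Kitaev \cite{VLRK}, Calabrese and Cardy \cite{CC} predicted that a block of $\ell$ spins has R\'enyi entropy $\frac c6(1+\frac1n)\log\ell$ to leading order. They also predicted how the entropy of an open chain depends on the position of the cut. Their calculation is carried out for integer $n$. It writes the entropy in terms of a partition function on an $n$-sheeted surface, and the logarithm comes from the branch points, as in the work of Cardy and Peschel \cite{CP}.

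These formulas have become a standard way to measure central charges. For chains that reduce to free fermions, they can be derived from the asymptotics of determinants \cite{JK,KM,FC}. For the Heisenberg antiferromagnet, which has $c=1$, they are supported by numerical work \cite{LSCA,CCEN}. We know of no proof of the coefficient of the logarithm for this chain, or for any conformally invariant critical chain without a free-particle description. The Bethe ansatz gives the ground state, but it has not given control of the reduced density matrix of a long block.

The Heisenberg chain is related to the critical random-cluster model with $q=4$, and to the six-vertex model with weights $(1,1,2)$. Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM} proved that the six-vertex height function converges to the Gaussian free field (GFF) in the plane. Averous, Duminil-Copin, He, Lammers and Manolescu extended this to simply connected planar domains \cite{A1}, and deduced that the loops converge to the conformal loop ensemble CLE$_4$ \cite{A2}.

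Two obstacles separate these results from the entropies. First, the relevant surfaces are not planar domains. Second, a ratio of partition functions is the probability of an exponentially unlikely event, which convergence in law does not control.

For the second obstacle we use the idea behind Camia's proof of the conformal covariance of percolation connection probabilities \cite{Camia}. In that proof a non-universal factor is divided out, and the conditioning on an event of vanishing probability is replaced by the conditioning on a macroscopic event. The replacement is justified by the FKG inequality and by open circuits, which act as stopping sets, and the result is evaluated in the loop ensemble. We apply this scheme to the event that a whole region is open, in place of the one-arm event. For the first obstacle we use reflection positivity, a tool that also appears in \cite{DKLM}, to pass from rectangles to branched surfaces.

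The loop representation of the chain is classical (see \cite{AN}), and it has been used to compute R\'enyi entropies numerically \cite{HGKM}. Grimmett, Osborne and Scudo \cite{GOS} used mixing estimates for random-cluster measures to bound entanglement away from criticality.

\subsection{Definitions and main results}
Let $L$ be even. The Hamiltonian
\[
H=\sum_{j=1}^{L-1}\mathbf S_j\cdot\mathbf S_{j+1}
\]
on $(\mathbb C^2)^{\otimes L}$ has a unique ground state $\Psi$ \cite{LM}. For a set $A$ of sites, let $\rho_A$ be the reduced density matrix of $\Psi$, and let
\[
S_n(A):=\frac1{1-n}\log\Tr\rho_A^n .
\]
The von Neumann entropy $S_1$, and the quantity $S_\infty=-\log\|\rho_A\|$, are obtained as limits in $n$.

We call a function $u$ \emph{slowly varying} if $u(N')-u(N)\to0$ whenever $N\to\infty$ with $N'/N$ bounded away from $0$ and $\infty$. This implies $u(N)=o(\log N)$.

\begin{theorem}\label{thm:open}
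For every integer $n\ge2$ there are slowly varying functions $u_{n,0}$ and $u_{n,1}$ such that, as $L\to\infty$,
\begin{equation}\label{eq:main}
S_n(\{1,\dots,\ell\})=\frac1{12}\Big(1+\frac1n\Big)\log\Big(\frac{2L}\pi\sin\frac{\pi\ell}L\Big)+u_{n,\,\ell\bmod2}(L)+o(1),
\end{equation}
uniformly for $\ell/L$ in compact subsets of $(0,1)$. For $\ell=L/2$, the same holds for $n=\frac12,\frac32,\frac52,\dots$
\end{theorem}

In particular, take two cuts of the same parity, at relative positions tending to $x$ and $y$. The difference of their entropies converges to $\frac1{12}(1+\frac1n)\log(\sin\pi x/\sin\pi y)$.

\begin{theorem}\label{thm:bulk}
Let $n\ge2$ be an integer. Let $A$ be a block of $\ell$ consecutive sites, with at least $\ell$ sites on each side of it. Then, as $\ell\to\infty$,
\[
S_n(A)=\frac16\Big(1+\frac1n\Big)\log\ell+o(\log\ell),
\]
uniformly in $L$ and in the position of $A$.
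\end{theorem}

Because of the uniformity, Theorem \ref{thm:bulk} also holds for infinite-volume limits of the ground states. Since $S_n$ is nonincreasing in $n$, and $\frac{n-1}nS_n\le S_\infty\le S_n$ for $n>1$, Theorem \ref{thm:open} has the following consequence.

\begin{corollary}
For $A=\{1,\dots,L/2\}$, the largest eigenvalue of $\rho_A$ is $L^{-1/12+o(1)}$, and
\[
\frac5{36}\le\liminf_{L\to\infty}\frac{S_1(A)}{\log L}\le\limsup_{L\to\infty}\frac{S_1(A)}{\log L}\le\frac14 .
\]
\end{corollary}

Two parts of the prediction are not proved here. Continuation of \eqref{eq:main} to $n=1$ suggests that $S_1(A)/\log L\to1/6$, and we only obtain the bounds above. The functions $u_{n,0}$ and $u_{n,1}$ are also expected to converge to a common non-universal constant. We only show that they vary slowly; their role is that of the implicit one-arm normalization in \cite{Camia}.

The only recent input is Theorem \ref{thm:input} below, which comes from the preprints \cite{A1,A2}. Section \ref{sec:loops} sets up the loop representation and states the known results that we use. Section \ref{sec:ratios} contains the proofs of the main theorems.

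\section{The loop representation and its scaling limit}\label{sec:loops}

\subsection{Loops and heights on tiled surfaces}
A \emph{tile} is a unit square. A \emph{surface} $\Sigma$ is a finite collection of tiles, glued along whole sides into a sphere with one or more holes. Its vertices are labeled \emph{primal} or \emph{dual}, with adjacent vertices labeled differently. Our surfaces will have straight sides, right-angled corners, and at most two conical points, of bounded angle.

Each tile is declared open or closed. In each tile we draw two arcs joining midpoints of sides. They turn around the two dual corners if the tile is open, and around the two primal corners if it is closed. Along the boundary, we join the two midpoints next to each dual boundary vertex. This produces a collection of loops. We set
\[
Z(\Sigma):=\sum_\omega 2^{\#\text{loops of }\omega},
\]
and write $\phi_\Sigma$ for the corresponding probability measure.

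Identify the primal vertices on each boundary component. By Euler's formula, the primal diagonals of the open tiles then form a random-cluster configuration with $q=4$ and $p=2/3$. The dual diagonals of the closed tiles form the dual random-cluster configuration, whose paths we call \emph{dual paths}. In particular, $\phi_\Sigma$ satisfies the FKG inequality.

If $\Sigma$ is a disk, give the loops independent fair signs, and let $h(v)$ be the sum of the signs of the loops surrounding the vertex $v$. This is the six-vertex height function \cite{BKW}. It vanishes at primal boundary vertices and changes by $\pm1$ along each side of a tile. Its weight is a product over tiles: a tile contributes $2$ if $h$ is constant on both of its diagonals, and $1$ otherwise. The total weight is $Z(\Sigma)$. We write $E_\Sigma$ for the expectation, and extend $h$ to $\Sigma$ by its value at the nearest vertex.

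For a set $A$ of tiles, let $W_A$ be the event that all tiles of $A$ are open. Let $\phi'=\phi_\Sigma(\,\cdot\mid W_F)$, where $F$ is any set of tiles. We use the Russo--Seymour--Welsh (RSW) estimate of \cite{DST}: a rectangle of fixed shape has an open crossing, and likewise a dual crossing, with probability bounded below, whatever the configuration outside a neighborhood of comparable size. For open crossings the boundary of $\Sigma$ and the conditioning on $W_F$ can only help, since both amount to declaring tiles open. Combining crossings by FKG gives open circuits, including circuits around a conical point. Hence the $\phi'$-probability that a dual path crosses an annulus of radii $r<R$ is at most $C(r/R)^\alpha$, for some $\alpha>0$.

The next lemma is the form in which we use open circuits as stopping sets. It controls a ratio, so it remains useful when $W_B$ is extremely unlikely.

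\begin{lemma}\label{lem:screen}
For any sets of tiles $A$ and $B$,
\[
\phi'(\text{no dual path joins $A$ to $B$})\;\phi'(W_B\mid W_A)\le\phi'(W_B)\le\phi'(W_B\mid W_A).
\]
\end{lemma}

\begin{proof}
The second inequality is FKG. For the first, reveal the dual clusters of all dual corners of tiles of $A$. Let $A'\supset A$ be the set of tiles with a corner in these clusters. By the Markov property of the dual model, the other tiles have law $\phi'(\,\cdot\mid W_{A'})$. If no dual path (possibly of length zero) joins $A$ to $B$, then $A'$ is disjoint from $B$. The conditional probability of $W_B$ is then $\phi'(W_B\mid W_{A'})\ge\phi'(W_B\mid W_A)$.
\end{proof}

\begin{corollary}\label{cor:local}
Fix $\varepsilon>0$, and let $B$ have diameter $O(N)$. Suppose that the $\varepsilon N$-neighborhood of $B$, together with the part of $F$ that it contains, is the same in two surfaces. Then the two values of $\phi'(W_B)$ differ by a factor that is bounded uniformly in $N$.
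\end{corollary}

\begin{proof}
Let $A$ be the complement of the neighborhood. Conditioning on $W_A$ deletes the dual diagonals of $A$, so $\phi'(W_B\mid W_A)$ is the same in both surfaces. A bounded number of open crossings separates $A$ from $B$, and Lemma \ref{lem:screen} applies.
\end{proof}

\subsection{The ground state}
We recall why traces of powers of $\rho_A$ are partition functions. For even $M$, let $P_M=[0,L]\times[-M,M]$, with the origin primal.

\begin{lemma}\label{lem:replica}
Let $A=\{\ell_1+1,\dots,\ell_2\}$, and let $n\ge2$ be an integer. Let $\widetilde P_M$ consist of $n$ copies of $P_M$, glued cyclically along $[\ell_1,\ell_2]\times\{0\}$. Then
\[
\Tr\rho_A^n=\lim_{M\to\infty}\frac{Z(\widetilde P_M)}{Z(P_M)^n}.
\]
\end{lemma}

\begin{proof}
Rotate every second spin by $\pi$ about the third axis, which does not affect the entropies. Then $\frac12-2\,\mathbf S_j\cdot\mathbf S_{j+1}$ becomes the Temperley--Lieb generator $e_j=|s\rangle\langle s|$, where $|s\rangle=|{\uparrow\downarrow}\rangle+|{\downarrow\uparrow}\rangle$. The ground state has zero magnetization, and its coordinates in that sector are positive \cite{LM}. We encode a spin configuration of this sector by the path $\eta$ with $\eta(0)=\eta(L)=0$ whose increments are the spins.

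Let $T(\eta,\eta')$ be the total weight of the height functions on $[0,L]\times[0,2]$ with bottom row $\eta$ and top row $\eta'$. This is the double-row transfer matrix with loop weight $2$, at its isotropic point. It commutes with $\sum_je_j$ by \cite{Skl}; see \cite{PRZ} for the Temperley--Lieb form. So $\Psi$ is a positive eigenvector of $T$.

Taking $\eta+1$ as the middle row shows that $T(\eta,\eta')>0$ if $\eta'=\eta$, or if $\eta'$ is obtained by raising a local minimum of $\eta$. As $T$ is symmetric, it is primitive. Let $\Psi_M(\eta)$ be the total weight of the height functions on the lower half of $P_M$ with top row $\eta$. By the Perron--Frobenius theorem, $\Psi_M/\|\Psi_M\|\to\Psi$.

We have $\|\Psi_M\|^2=Z(P_M)$. In the trace of the $n$th power of the reduced matrix of $\Psi_M$, the increments of $2n$ half-rectangles are matched according to the gluing of $\widetilde P_M$. Each loop of $\widetilde P_M$ admits two consistent choices of increments, so this trace is $Z(\widetilde P_M)$.
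\end{proof}

If $\ell_1=0$, then $\widetilde P_M$ is a disk. If $0<\ell_1<\ell_2<L$, it is a sphere with $n$ holes.

\subsection{The scaling limit}
We rescale by $1/N$ and write $h(f)=\int f(z)h(Nz)\,dz$. On a surface of diameter $O(N)$, at most $O(N)$ loops surround a vertex, so $E\,h(v)^2=O(N)$. Changes of $f$ of size $O(1/N)$ in $L^1$ are therefore negligible, and we ignore roundings to the lattice.

For a simply connected surface $\Omega$, let $G_\Omega$ be the inverse of the Dirichlet Laplacian $-\Delta$. We write $\mathbb E_\Omega$ for the expectation under which $h$ is the GFF with covariance $\sigma^2G_\Omega$, where $\sigma^2=2/\pi$.

\begin{theorem}[\cite{A1,A2}]\label{thm:input}
Let $D_N$ be rectangles with primal corners such that $D_N/N$ converges to a rectangle $D$.
\begin{enumerate}
\item For bounded, piecewise smooth functions $f$ of compact support in $D$, the variables $h(f)$ converge jointly in law to their counterparts under $\mathbb E_D$.
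\item The outermost loop around a given point of $D$ converges in law, as a curve, to the corresponding loop of CLE$_4$ in $D$.
\end{enumerate}
\end{theorem}

These are special cases of Theorems 2.1 and 1.1 of \cite{A2}, after exchanging primal and dual; the first is proved in \cite{A1}.

Let $\mu$ be the Brownian loop measure, in the normalization of \cite{LW}. It is conformally invariant. Let $m_\Omega(A,B)$ be the mass of the loops in $\Omega$ that meet both $A$ and $B$. We need three facts about the continuum.

\smallskip
\noindent\emph{Loop soups.} The outermost loops of CLE$_4$ are the outer boundaries of the outermost clusters of a Poisson process of loops with intensity $\frac12\mu$. Only finitely many clusters exceed any given diameter, and none touches the boundary (\cite{SW}; see \cite{Lupu} for the normalization).

\smallskip
\noindent\emph{Windings.} Let $z\in\Omega'\subset\Omega$, with both domains simply connected, and let $\rad$ denote the conformal radius seen from $z$. For every integer $j\neq0$,
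\begin{equation}\label{eq:wind}
\mu(\gamma\subset\Omega,\ \gamma\not\subset\Omega',\ \gamma\text{ winds $j$ times around }z)=\frac1{2\pi^2j^2}\log\frac{\rad\Omega}{\rad\Omega'}.
\end{equation}
For concentric disks this follows by scaling from \cite{GT}; see also \cite{CGK}. The general case follows by comparing each domain with a small disk around $z$ and using conformal invariance.

\smallskip
\noindent\emph{Traces of the GFF.} A \emph{cap} of $\Omega$ is a rectangle $C\subset\Omega$ with three sides on $\partial\Omega$. Its fourth side $I$ is its \emph{chord}. If $C$ has width $w$ and depth $b$, a \emph{slab} is the part $K$ of $C$ at distance at least $a$ from $I$, where $0<a<b$. Write the trace of the GFF on $I$ as $\sum_k\xi_k\sin(k\pi y/w)$, and set
\[
e_K:=\exp\Big(-\frac1{2\sigma^2}\sum_{k\ge1}\frac{k\pi}2\Big(\coth\frac{k\pi a}w-\coth\frac{k\pi b}w\Big)\xi_k^2\Big)\in(0,1].
\]
The sum is the difference between the Dirichlet energies of the harmonic extensions of the trace to $C\setminus K$ and to $C$. On the side of $I$ opposite to $K$, the GFF of $\Omega\setminus K$ has density $e_K/\mathbb E_\Omega[e_K]$ with respect to the GFF of $\Omega$, and
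\begin{equation}\label{eq:dub}
\mathbb E_\Omega[e_K]=\exp\big(-\tfrac12m_\Omega(I,K)\big).
\end{equation}
See \cite[Sections 2 and 4]{Dub}. Indeed, let $\Pi$ be the kernel of Brownian motion that starts on $I$, reaches $K$, and returns to $I$ within $\Omega$. Removing $K$ multiplies the covariance of the trace by $1-\Pi$, and $\det(1-\Pi)=e^{-m_\Omega(I,K)}$. These statements are conformally invariant, so $\Omega$ may have a conical point outside $C$.

\section{Scaling limit of ratios of partition functions}\label{sec:ratios}

We take lattice slabs to have even thickness and primal corners. If all tiles of a slab $K$ are open, the loops are those of $\Sigma\setminus K$, together with a fixed number of small loops. Hence
\begin{equation}\label{eq:slab}
\phi_\Sigma(W_K)=c(K)\,\frac{Z(\Sigma\setminus K)}{Z(\Sigma)},
\end{equation}
where $c(K)$ depends only on $K$.

\subsection{Rectangles}
We begin with the correlation between the events that the two ends of a rectangle are open. Neither event is visible in the scaling limit. We replace one of them by the presence of a thin macroscopic loop that almost cuts the rectangle in two. From the outside, such a loop looks like an open region, and open circuits close the two small gaps that it leaves. Only an upper bound will be needed.

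\begin{lemma}\label{lem:rect}
Let $D=(-b,b)\times(0,w)$ and $K=[-b,-a]\times[0,w]$, where $0<a<b$, and let $K'$ be the mirror image of $K$. Let $D_N,K_N,K_N'$ be lattice versions whose rescalings converge to these sets. Then
\[
q_N:=\frac{\phi_{D_N}(W_{K_N'}\mid W_{K_N})}{\phi_{D_N}(W_{K_N'})}\qquad\text{satisfies}\qquad\limsup_{N\to\infty}q_N\le\exp\big(\tfrac12m_D(K,K')\big).
\]
\end{lemma}

\begin{proof}
Fix a small $\varepsilon>0$ and $\delta\in(0,\varepsilon/2)$. Let $\mathcal T$ be the $\delta$-neighborhood of the boundary of $[-a-\varepsilon,-a+\varepsilon]\times[\varepsilon,w-\varepsilon]$. Let $\mathcal E$ be the event that the outermost loop around $z_0=(-a,w/2)$ lies in $\mathcal T$. We omit the index $N$ from lattice sets.

\smallskip
\noindent\emph{Step 1: changing the conditioning.}
Let $\gamma\subset\mathcal T$ be a possible value of the outermost loop. Its outer side is primal. Let $F$ be the set of tiles with a dual corner inside $\gamma$. Given that $\gamma$ is a loop, the tiles outside $F$ have law $\phi_D(\,\cdot\mid W_F)$. The further requirement that $\gamma$ be outermost says that no dual circuit surrounds it, which is an increasing event. So, by FKG,
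\[
\phi_D(W_{K'}\mid\gamma\text{ is the outermost loop})\ge\phi_D(W_{K'}\mid W_F).
\]

Let $A$ be the set of tiles within distance $3\varepsilon$ of $(-a,0)$ or $(-a,w)$. The set $F\cup A$ contains the rightmost column of $K$. To the right of this column, opening it has the same effect as opening all of $K$. By Lemma \ref{lem:screen}, RSW and FKG,
\[
\phi_D(W_{K'}\mid W_F)\ge(1-C\varepsilon^\alpha)\,\phi_D(W_{K'}\mid W_{F\cup A})\ge(1-C\varepsilon^\alpha)\,\phi_D(W_{K'}\mid W_K).
\]
Summing over $\gamma$ gives
\begin{equation}\label{eq:step1}
\phi_{D\setminus K'}(\mathcal E)=\frac{\phi_D(\mathcal E\cap W_{K'})}{\phi_D(W_{K'})}\ge(1-C\varepsilon^\alpha)\,q_N\,\phi_D(\mathcal E).
\end{equation}

For all but countably many $\delta$, the event $\mathcal E$ is a continuity event for CLE$_4$ in both rectangles. By Theorem \ref{thm:input}, its two lattice probabilities then converge to the continuum ones, $\mathbb P_{D\setminus K'}(\mathcal E)$ and $\mathbb P_D(\mathcal E)$. These are positive by RSW. Indeed, $\mathcal E$ occurs if $\mathcal T$ contains a dual circuit around $z_0$, and outside it an open circuit connected to the boundary.

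\smallskip
\noindent\emph{Step 2: evaluation in the continuum.}
Let $\mathcal E^*\supset\mathcal E$ be the event that some cluster of the loop soup has an outer boundary that lies in $\mathcal T$ and surrounds $z_0$. Let $K^\varepsilon$ be the part of $D$ to the left of the abscissa $-a+2\varepsilon$. The soup in $D$ is the soup in $D\setminus K'$, together with an independent soup of loops meeting $K'$. If none of the latter meets $K^\varepsilon$, the event $\mathcal E^*$ is preserved. Hence
\[
\mathbb P_D(\mathcal E^*)\ge e^{-\frac12m_D(K^\varepsilon,K')}\,\mathbb P_{D\setminus K'}(\mathcal E).
\]

On $\mathcal E^*$, consider the innermost of the outer boundaries in its definition. The closed region that it bounds is a stopping set, so the loops avoiding this region form a loop soup in its complement. If $\mathcal E$ fails, these loops contain a cluster that surrounds the region. Such a cluster has diameter at least $w/2$, and comes within distance $2\varepsilon$ of $(-a,0)$. Let $\beta(\varepsilon)$ be the probability that the soup in $D$ has a cluster with these two properties. By monotonicity in the domain,
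\[
\mathbb P_D(\mathcal E)\ge(1-\beta(\varepsilon))\,\mathbb P_D(\mathcal E^*).
\]
Since large clusters are finite in number and avoid the boundary, $\beta(\varepsilon)\to0$.

Combining these bounds with \eqref{eq:step1}, we obtain
\[
\limsup_{N\to\infty}q_N\le\frac{e^{\frac12m_D(K^\varepsilon,K')}}{(1-C\varepsilon^\alpha)(1-\beta(\varepsilon))}.
\]
Letting $\varepsilon\to0$ proves the lemma.
\end{proof}

\subsection{Surfaces with a conical point}
Let $k\ge2$ be even, and let $s_j$, $j\in\mathbb Z/k\mathbb Z$, be positive integers. Glue rectangles of sizes $s_j\times s_{j+1}$ cyclically around a common corner, called the \emph{tip}. Consecutive rectangles share a \emph{ray}, of length $s_j$. We call the result a \emph{cone}, and we require its outer corners to be primal. A sequence of cones $\Sigma_N$ is \emph{regular} if $k$ is fixed and each $s_j/N$ has a positive finite limit. The index $N$ may run along a subsequence. We write $\Sigma$ for the limit of $\Sigma_N/N$.

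A segment perpendicular to a ray, across the two rectangles that share this ray, cuts off a cap $C$. These caps cover $\Sigma$, except for the tip. Let $\theta$ be the reflection in the chord $I$ of $C$. The \emph{double} $D=C\cup\theta C$ is a planar rectangle. The next lemma bounds expectations on the cone by expectations on the double.

\begin{lemma}\label{lem:rp}
Let $\Sigma_N$ be regular, and fix a cap $C$. Let $F$ be a function of the heights in the closed cap. Let $F'$ be a function of the heights in the closure of its complement, with $|F'|\le1$. Then, for a constant $C_0$ independent of $N$, $F$ and $F'$,
\[
\big|E_{\Sigma_N}[FF']\big|^2\le C_0\,E_{D_N}\big[F\cdot\overline{F\circ\theta}\,\big]\le C_0\,E_{D_N}\big[|F|^2\big].
\]
\end{lemma}

\begin{proof}
Let $R$ be the complement of the cap. For a height profile $\eta$ on $I$, let $\psi_C(\eta;F)$ be the weighted sum of $F$ over the height functions on $C$ with this profile. Put $\psi_C(\eta)=\psi_C(\eta;1)$, and define $\psi_R$ in the same way. By the Cauchy--Schwarz inequality,
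\begin{align*}
Z(\Sigma_N)^2\,\big|E_{\Sigma_N}[FF']\big|^2&\le\sum_\eta\psi_R(\eta)^2\sum_\eta|\psi_C(\eta;F)|^2\\
&=Z(R\cup\theta R)\,Z(D_N)\,E_{D_N}\big[F\cdot\overline{F\circ\theta}\,\big].
\end{align*}
Here $R\cup\theta R$ denotes two copies of $R$ glued along $I$.

Let $B$ consist of the two columns of tiles adjacent to $I$. On $W_B$, the only loops crossing $I$ are the small ones around its dual vertices. So, for $X,Y\in\{C,R\}$ glued along $I$, the quantity $Z(X\cup Y)\,\phi_{X\cup Y}(W_B)$ has the form $\zeta(X)\zeta(Y)$. Therefore
\[
\frac{Z(R\cup\theta R)\,Z(D_N)}{Z(\Sigma_N)^2}=\frac{\phi_{\Sigma_N}(W_B)^2}{\phi_{R\cup\theta R}(W_B)\,\phi_{D_N}(W_B)}.
\]
The three surfaces agree in a macroscopic neighborhood of $I$, so the right-hand side is bounded by Corollary \ref{cor:local}. The second inequality of the lemma follows from Cauchy--Schwarz and symmetry.
\end{proof}

Lemma \ref{lem:rp} transfers the local Gaussian identities of the GFF from rectangles to the cone. These identities leave open the possibility of a harmonic contribution that is singular at the tip. We exclude it by reflecting the heights inside an open circuit.

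\begin{proposition}\label{prop:gff}
Let $\Sigma_N$ be regular. For smooth functions $f$ with compact support away from the boundary and the tip, the variables $h(f)$ converge jointly in law to their counterparts under $\mathbb E_\Sigma$.
\end{proposition}

\begin{proof}
Call such functions admissible. Put $\|f\|^2=\int fG_\Sigma f$ and
\[
\Phi_N(f):=e^{\sigma^2\|f\|^2/2}\,E_{\Sigma_N}\big[e^{ih(f)}\big].
\]
By linearity of $f\mapsto h(f)$, it is enough to show that $\Phi_N(f)\to1$ for every admissible $f$.

\smallskip
\noindent\emph{Step 1: adding a Laplacian.} We claim that, for admissible $f$ and $\varphi$,
\begin{equation}\label{eq:shift}
\Phi_N(f+\Delta\varphi)-\Phi_N(f)\longrightarrow0 .
\end{equation}
By a partition of unity, we may assume that $\varphi$ is supported in the interior of one cap $C$. Set
\[
\kappa=\exp\Big(-\frac{\sigma^2}2\int\big(|\nabla\varphi|^2-2f\varphi\big)\Big),\qquad F=e^{ih(f\mathbf 1_C+\Delta\varphi)}-\kappa\,e^{ih(f\mathbf 1_C)} .
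\]
Under $\mathbb E_D$, given the field in $\theta C$, the field in $C$ is a harmonic function plus an independent GFF of $C$. The harmonic function is orthogonal to $\Delta\varphi$. Adding $\Delta\varphi$ to the test function increases the conditional variance by $\sigma^2\int(|\nabla\varphi|^2-2f\varphi)$. So $F$ has conditional mean zero, and $\mathbb E_D[F\cdot\overline{F\circ\theta}\,]=0$.

Theorem \ref{thm:input} and Lemma \ref{lem:rp}, with $F'=e^{ih(f\mathbf 1_{\Sigma\setminus C})}$, now give
\[
E_{\Sigma_N}\big[e^{ih(f+\Delta\varphi)}\big]-\kappa\,E_{\Sigma_N}\big[e^{ih(f)}\big]\longrightarrow0.
\]
This is \eqref{eq:shift}, because $\|f+\Delta\varphi\|^2-\|f\|^2=\int(|\nabla\varphi|^2-2f\varphi)$.

\smallskip
\noindent\emph{Step 2: moving the test function to the boundary and the tip.}
Let $v=G_\Sigma f$. It vanishes on the boundary and is Lipschitz near it. Near the tip it is bounded and harmonic. Multiply $v$ by a cutoff within distance $\delta$ of the boundary, and by a logarithmic cutoff between distances $\delta^2$ and $\delta$ from the tip. This gives an admissible $\varphi_\delta$, and each of the two modifications has Dirichlet energy tending to $0$ with $\delta$. Thus
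\[
f+\Delta\varphi_\delta=b_\delta+t_\delta,\qquad\|b_\delta\|\to0,\quad\|t_\delta\|\to0,
\]
where $b_\delta$ is supported within distance $\delta$ of the boundary, and $t_\delta$ within distance $\delta$ of the tip. Moreover $\int t_\delta=0$, since $v$ has no flux through a small circle around the tip.

Split $b_\delta=\sum_j\chi_jb_\delta$, using a fixed smooth partition of unity near the boundary that is subordinate to finitely many caps. Multiplication by $\chi_j$ maps $H_0^1$ of the corresponding double boundedly into $H_0^1(\Sigma)$. Hence the variance of $h(\chi_jb_\delta)$ for the GFF of that double is $O(\|b_\delta\|^2)$. Apply Lemma \ref{lem:rp} to $F=|e^{ih(\chi_jb_\delta)}-1|$, and use Theorem \ref{thm:input}. This gives
\begin{equation}\label{eq:bdry}
\lim_{\delta\to0}\limsup_{N\to\infty}E_{\Sigma_N}\big|e^{ih(b_\delta)}-1\big|=0 .
\end{equation}

\smallskip
\noindent\emph{Step 3: the tip.}
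Fix a ball around the tip that is disjoint from the support of $f$. With probability at least $1-C\delta^\alpha$, it contains an open circuit surrounding the support of $t_\delta$. Reverse the signs of all loops inside the outermost such circuit. This preserves the law and the value of $h(f)$. It changes the sign of $h(t_\delta)$, because $\int t_\delta=0$. Therefore
\begin{equation}\label{eq:tip}
\big|E_{\Sigma_N}e^{ih(f+t_\delta)}-E_{\Sigma_N}e^{ih(f-t_\delta)}\big|\le C\delta^\alpha .
\end{equation}

Write $\approx$ for equality up to errors that vanish as $N\to\infty$ and then $\delta\to0$. By \eqref{eq:shift}, \eqref{eq:bdry} and \eqref{eq:tip},
\begin{align*}
\Phi_N(2f)&\approx\Phi_N(f+t_\delta+b_\delta)\approx\Phi_N(f+t_\delta)\\
&\approx\Phi_N(f-t_\delta)\approx\Phi_N(f-t_\delta-b_\delta)\approx\Phi_N(0)=1 .
\end{align*}
Since $f$ was arbitrary, the proof is complete.
\end{proof}

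We can now determine the effect of removing a slab from a cone. This effect is the expectation of a function of the heights on the chord. A priori, that function could depend on microscopic details that the GFF does not record. Lemma \ref{lem:rect} rules this out, because it shows that the GFF accounts for the whole $L^2$ norm of the function.

\begin{proposition}\label{prop:ratio}
Let $\Sigma_N$ be regular, and fix a cap $C$ with chord $I$ and double $D$. Let $K_N$ be lattice slabs such that $K_N/N$ converges to a slab $K$ of $C$. Then
\[
\frac{Z(\Sigma_N\setminus K_N)}{Z(\Sigma_N)}\cdot\frac{Z(D_N)}{Z(D_N\setminus K_N)}\longrightarrow\exp\Big(\frac{m_D(I,K)-m_\Sigma(I,K)}2\Big).
\]
\end{proposition}

\begin{proof}
In the notation of Lemma \ref{lem:rp}, let
\[
g_N(\eta):=\frac{\psi_{C\setminus K}(\eta)}{\psi_C(\eta)}\cdot\frac{Z(D_N)}{Z(D_N\setminus K_N)},\qquad g:=\frac{e_K}{\mathbb E_D[e_K]} .
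\]
Note that $\psi_C(\eta)>0$ whenever $\psi_{C\setminus K}(\eta)>0$. The left-hand side in the statement is $E_{\Sigma_N}[g_N]$. By \eqref{eq:dub}, the right-hand side is $\mathbb E_\Sigma[g]$.

By symmetry, $g_N$ is the density of the law of the heights in $C$ for $D_N\setminus\theta K_N$, with respect to their law for $D_N$. The function $g$ is the corresponding density for the GFF. In particular, \eqref{eq:dub} gives
\[
\mathbb E_D[g^2]=\mathbb E_{D\setminus\theta K}[g]=e^{\frac12(m_D(I,K)-m_{D\setminus\theta K}(I,K))}=e^{\frac12m_D(K,\theta K)} .
\]
On the lattice, \eqref{eq:slab} gives
\[
E_{D_N}[g_N^2]=\frac{Z(D_N\setminus(K_N\cup\theta K_N))\,Z(D_N)}{Z(D_N\setminus K_N)^2}=q_N .
\]
Lemma \ref{lem:rect} thus says that $\limsup_N E_{D_N}[g_N^2]\le\mathbb E_D[g^2]$.

The trace of the GFF on $I$ is determined by the field in the interior of $C$, and $g$ is bounded. So, given $\varepsilon>0$, there is a bounded continuous function $X$ of finitely many variables $h(f_i)$, with $f_i\in C_c^\infty(C)$, such that
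\[
\mathbb E_D[(g-X)^2]+\mathbb E_\Sigma[(g-X)^2]\le\varepsilon^2 .
\]
By Theorem \ref{thm:input}, we have $E_{D_N}[X^2]\to\mathbb E_D[X^2]$ and
\[
E_{D_N}[g_NX]=E_{D_N\setminus\theta K_N}[X]\longrightarrow\mathbb E_{D\setminus\theta K}[X]=\mathbb E_D[gX].
\]
Expanding the square, we get $\limsup_NE_{D_N}[(g_N-X)^2]\le\varepsilon^2$.

By Lemma \ref{lem:rp}, it follows that $\limsup_N|E_{\Sigma_N}[g_N-X]|\le\sqrt{C_0}\,\varepsilon$. By Proposition \ref{prop:gff}, $E_{\Sigma_N}[X]$ converges to $\mathbb E_\Sigma[X]$, which is within $\varepsilon$ of $\mathbb E_\Sigma[g]$. Letting $\varepsilon\to0$ concludes the proof.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:open} and \ref{thm:bulk}}
Let $\Sigma$ be a cone made of $k$ rectangles. Let $\Sigma^{(p)}$ be its $p$-fold cover branched at the tip, which is again a cone. If $z$ is the flat coordinate centered at the tip, then $z^{4/k}$ is a conformal coordinate there. Let $\rad\Sigma$ be the conformal radius of $\Sigma$ seen from the tip, in this coordinate. For lattice cones it is computed in lattice units. Define
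\[
Y_p(\Sigma):=\log\frac{Z(\Sigma^{(p)})}{Z(\Sigma)^p}+\frac1{12}\Big(p-\frac1p\Big)\log\rad\Sigma .
\]
The \emph{type} of a cone consists of $k$, the label of the tip, and the parities of the ray lengths.

\begin{proposition}\label{prop:cover}
For each type and each integer $p\ge1$, there is a slowly varying function $y_p$ such that $Y_p(\Sigma_N)-y_p(N)\to0$ for every regular sequence of that type.
\end{proposition}

\begin{proof}
Let $\Sigma_N'=\Sigma_N\setminus K_N$, with $K_N$ as in Proposition \ref{prop:ratio}. Thus $\Sigma_N'$ is obtained by shortening one ray. The cap $C$ has $p$ disjoint lifts $C_i$ to $\Sigma^{(p)}$, with chords $I_i$ and slabs $K_i$. Remove these slabs one at a time, and let $\Omega_i=\Sigma^{(p)}\setminus(K_1\cup\dots\cup K_{i-1})$.

Apply Proposition \ref{prop:ratio} to each of these removals, and to $\Sigma_N$ itself. The non-universal factors coming from $D_N$ cancel, and we obtain
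\[
\log\frac{Z(\Sigma_N'^{\,(p)})}{Z(\Sigma_N')^p}-\log\frac{Z(\Sigma_N^{(p)})}{Z(\Sigma_N)^p}\longrightarrow\frac12\Big(p\,m_\Sigma(I,K)-\sum_{i=1}^pm_{\Omega_i}(I_i,K_i)\Big).
\]
Classifying loops by the smallest $i$ for which they meet $K_i$, we see that the sum is the mass of the loops in $\Sigma^{(p)}$ whose projection meets both $I$ and $K$. A loop in $\Sigma$ has $p$ closed lifts if its winding number around the tip is divisible by $p$, and none otherwise. A loop that meets $K$ and has nonzero winding number necessarily meets $I$. By \eqref{eq:wind}, the limit therefore equals
\[
\frac p2\sum_{j\notin p\mathbb Z}\frac1{2\pi^2j^2}\log\frac{\rad\Sigma}{\rad\Sigma'}=\frac1{12}\Big(p-\frac1p\Big)\log\frac{\rad\Sigma}{\rad\Sigma'} .
\]
In other words, $Y_p(\Sigma_N')-Y_p(\Sigma_N)\to0$.

Any two regular sequences of the same type can be reduced to a common one by shortening their rays in turn. Hence the difference of their values of $Y_p$ tends to $0$. Fix one such sequence $\Sigma^*_N$, and put $y_p(N)=Y_p(\Sigma^*_N)$. If $N'/N$ has a positive finite limit, then $\Sigma^*_{N'}$ is also regular at scale $N$. By passing to subsequences, we conclude that $y_p$ is slowly varying.
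\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}]
By compactness, we may assume that $\ell/L$ converges in $(0,1)$ and that the parity of $\ell$ is fixed. The rectangle $P_M$ is a cone with $k=4$, tip $(\ell,0)$, and ray lengths $L-\ell,M,\ell,M$. For $A=\{1,\dots,\ell\}$ and integer $n$, Lemma \ref{lem:replica} reads
\[
\log\Tr\rho_A^n=\lim_{M\to\infty}r(M),\qquad r(M):=\log\frac{Z(P_M^{(n)})}{Z(P_M)^n}.
\]

We first show that this limit is uniform in $L$. Passing from $M=(j+1)L$ to $M=jL$ removes two slabs from the rectangle, and their $2n$ lifts from the cover. Each slab $K$ lies at the end of a corridor of width $L$ and length $(j-1)L$. By RSW, a dual path traverses this corridor with probability at most $Ce^{-\alpha'j}$, for some $\alpha'>0$.

By Lemma \ref{lem:screen}, conditioning all tiles beyond the corridor to be open changes the probability of $W_K$ by a factor $1+O(e^{-\alpha'j})$. The conditional probability is the same for a slab and for each of its lifts. So \eqref{eq:slab} gives $|r((j+1)L)-r(jL)|\le Ce^{-\alpha'j}$ for large $j$, and hence
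\[
\big|\log\Tr\rho_A^n-r(jL)\big|\le C'e^{-\alpha'j},
\]
uniformly in $L$.

For fixed $j$, Proposition \ref{prop:cover} with $N=L$ gives
\[
r(jL)=-\frac1{12}\Big(n-\frac1n\Big)\log\rad P_{jL}+y_n(L)+o(1),
\]
where $y_n$ does not depend on $j$. As $j\to\infty$, $L^{-1}\rad P_{jL}$ tends to the value $\frac2\pi\sin\frac{\pi\ell}L$ for the infinite strip. Let $L\to\infty$, then $j\to\infty$, and divide by $1-n$. This proves \eqref{eq:main}.

Now let $\ell=L/2$ and $n=p/2$, with $p$ odd. View $\Psi_M$ as a matrix indexed by the left half of $\eta$ and the mirror image of its right half. Summing last over the heights on the vertical axis of symmetry shows that this matrix is positive semidefinite. Hence $\Tr\rho_A^n=\lim_M\Tr\Psi_M^p/(\Tr\Psi_M^2)^n$.

Let $Q_M$ be the cone with $k=2$ and ray lengths $L/2$ and $M$. Then $\Tr\Psi_M^p=Z(Q_M^{(p)})$, $Q_M^{(2)}=P_M$, and $\rad Q_M=(\rad P_M)^2$. Therefore
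\[
\log\frac{\Tr\Psi_M^p}{(\Tr\Psi_M^2)^n}=Y_p(Q_M)-n\,Y_2(Q_M)-\frac1{12}\Big(n-\frac1n\Big)\log\rad P_M .
\]
The corridor estimate applies to $Q_M$ and its covers without change, and Proposition \ref{prop:cover} again gives \eqref{eq:main}.
\end{proof}

For a block in the bulk there are two branch points. We show that, up to bounded factors, each contributes as it would on a cone of size $\ell$.

\begin{proof}[Proof of Theorem \ref{thm:bulk}]
Let $P=P_M$ and $\widetilde P=\widetilde P_M$ be as in Lemma \ref{lem:replica}, with $M\ge L$. We write $\asymp$ for equality up to factors bounded in terms of $n$ only.

Let $U_1$ and $U_2$ be the squares of half-side $\lfloor\ell/4\rfloor$ centered at the two branch points. Let $V$ consist of the two rows of tiles along the cut between these squares, and put $B=U_1\cup U_2\cup V$. Tildes denote preimages in $\widetilde P$.

On $W_{\widetilde B}$, the only loops that cross the cut are small ones around dual vertices. The loops on $\widetilde P$ are then those of $n$ separate copies of $P$, except for the small loops around the branch points themselves. Hence
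\[
Z(\widetilde P)\,\phi_{\widetilde P}(W_{\widetilde B})\asymp\big(Z(P)\,\phi_P(W_B)\big)^n .
\]

Expand both probabilities by conditioning successively on $U_1$, $U_2$ and $V$. On $\widetilde P$, condition on the $n$ lifts of $V$ one at a time. The $\ell/8$-neighborhood of each lift is a copy of that of $V$, including the tiles already conditioned to be open. By Corollary \ref{cor:local}, the factors corresponding to $V$ cancel up to constants. By the same corollary, the conditioning on the first square can be dropped from the factor corresponding to the second. Thus
\[
\frac{Z(\widetilde P)}{Z(P)^n}\asymp\tau_1\tau_2,\qquad\tau_i:=\frac{\phi_P(W_{U_i})^n}{\phi_{\widetilde P}(W_{\widetilde U_i})}.
\]

Let $\Sigma_i$ be a cone with $k=4$ and ray lengths $\ell+O(1)$, whose tip has the same label as the $i$th branch point. Repeat the argument on $\Sigma_i$, with one square around the tip and a band $V$ joining it to the boundary. Using Corollary \ref{cor:local} once more, we find that $Z(\Sigma_i^{(n)})/Z(\Sigma_i)^n\asymp\tau_i$. Proposition \ref{prop:cover} then gives
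\[
\log\tau_i=-\frac1{12}\Big(n-\frac1n\Big)\log\ell+o(\log\ell).
\]
All these estimates are uniform in $M$, $L$ and the position of the block. Letting $M\to\infty$ and dividing by $1-n$ proves the theorem.
\end{proof}

\end{document}
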